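# The First Order Electroweak Phase Transition: A Nonperturbative Proof for a Light Higgs Scalar

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the lattice SU(2)-Higgs model with the standard Wilson action, with or without hypercharge, has a first order phase transition for weak gauge coupling and a light scalar. The proof covers the three dimensional high temperature theory and the four dimensional theory at nonzero temperature. It rests on two-sided bounds for a gauge invariant effective potential. These hold down to vanishing scalar field, where the gauge bosons interact strongly. They determine the transition point and the jump of the scalar condensate with vanishing relative error. The lattice spacing may tend to zero in units of the inverse W mass, jointly with the ratio of quartic to squared gauge coupling.

## 1 Introduction

Gauge field fluctuations have long been expected to make the Higgs transition discontinuous if the scalar is light [2]. The argument compares two minima of the one loop potential. One of them lies at vanishing field, where the loop expansion of a nonabelian theory breaks down [3]. Bergerhoff and Wetterich [1] extended the accessible range of fields by including the running of the three dimensional gauge coupling. Below a field value $\Phi_{np}$ they had to parametrize W-boson condensation by an undetermined constant $K$. Their critical temperature, barrier and "lower bounds" on $T_c$ are therefore estimates.

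Much has been learned since. Simulations find a first order line ending at $x=\lambda_3/g_3^2\simeq0.098$, and a crossover for the physical Higgs mass [4,5]. The expansion in $x$ is known to three loops, the last order accessible to perturbation theory [6]. Neither approach proves that the transition exists or bounds the remainder of the expansion.

Rigorous work on gauge-Higgs models has produced regions of analyticity [7], as well as Gaussian limits and correlation decay for scalars of fixed length [8]. First order transitions have been proved for Potts gauge models [9] and for continuous groups with specially designed, strongly nonlinear plaquette actions [10]. We know of no proof of the fluctuation induced transition of [2].

In this work we give such a proof. We first bound the exact potential from above and below, including the region $\Phi<\Phi_{np}$. We then show that the infinite volume free energy has a discontinuous derivative. The results are equations (20) and (27). The limiting values are the familiar one loop expressions. What is new is the existence of the transition and a bound on all corrections, obtained without truncation and without assumptions about confinement.

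Several ideas are borrowed. Chatterjee [11] computed the leading pure Yang-Mills free energy by comparing boxes in axial gauge with a Gaussian theory. Chessboard estimates were applied to first order transitions in [9], and combined with Gaussian free energies by Biskup, Chayes and Kivelson [12]. Our last step is a forbidden gap argument in the sense of Biskup and Kotecký [13]. Fermions are omitted, as in [1].

## 2 Constrained partition function

We work on a periodic lattice $\Lambda$ with $L^3$ sites. The doublet at site $i$ is a quaternion $\psi_i\in\mathbb R^4$, and we put $s_i=|\psi_i|$, $t_i=s_i^2$. A link variable $U=(u,v)\in SU(2)\times U(1)$ consists of a unit quaternion and a phase, and acts by $U\psi=u\psi\bar v$. With $z=g'^2/g^2$ we use the bi-invariant distance $|U-U'|^2=|u-u'|^2+|v-v'|^2/z$. For $z=0$ the factor $U(1)$ is omitted, which gives the model of [1].

The action is

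$$S=\frac\beta2H+\sum_iV_0(s_i),\qquad H=\sum_p|1-U_p|^2+\sum_{(ij)}|\psi_i-U_{ij}\psi_j|^2,\tag{1}$$

where $V_0(s)=\mu s^2+\nu s^4$. For lattice spacing $a$ and bare potential $m_0^2\varphi^\dagger\varphi+\lambda_3(\varphi^\dagger\varphi)^2$ one has

$$\beta=\frac4{g_3^2a},\qquad t=\frac12a^2g_3^2\varphi^\dagger\varphi,\qquad\mu=\frac12\beta a^2m_0^2,\qquad\nu=\beta x .\tag{2}$$

Thus $s$ is the field dependent W mass in lattice units.

We fix $z\ge0$ and any $\nu_0>0$, and assume throughout that

$$\beta\ge\beta_0,\qquad\nu_0\le\nu\le\beta^{1/31},\tag{3}$$

with $\beta_0$ sufficiently large. The number $\beta_0$ and the positive constants $c,C$ depend only on $z$ and $\nu_0$. We write $X\asymp Y$ for $cY\le X\le CY$. Our block size and accuracy are

$$N=\lfloor\beta^{1/10}\rfloor,\qquad\epsilon=\beta^{-1/10}\ln^3\beta .\tag{4}$$

By (3), $\epsilon\nu^3\le\beta^{-1/310}\ln^3\beta$ tends to zero.

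The partition function $Z$ is the integral of $e^{-S}$ with normalized Haar measure for the links and Lebesgue measure for the scalars. For $J\subset[0,\infty)$, let $Z(J)$ be the same integral restricted to $s_i\in J$ for all $i$. With $J_s=\{s'\ge0:|s'-s|\le\beta^{-1/4}\}$ we define

$$f(\mu)=-\lim\frac{\ln Z}{|\Lambda|},\qquad V_{\rm eff}(s)=-\lim\frac{\ln Z(J_s)}{|\Lambda|}.\tag{5}$$

The limits are taken along $L=2N,4N,8N,\dots$ They exist by monotonicity, since a symmetric transfer operator obeys $\mathrm{Tr}\,\mathcal T^{2L}\le(\mathrm{Tr}\,\mathcal T^L)^2$ for even $L$.

The potential $V_{\rm eff}$ is gauge invariant and involves no infrared cutoff for the gauge field. The function $f$ is concave, and wherever it is differentiable $f'=\lim\langle t_i\rangle$.

## 3 One loop potential

For $A$ in the Lie algebra and $|\psi|^2=t$, the form $|A\psi|^2$ has eigenvalues $c_bt$ with $(c_b)=(1,1,1+z,0)$. We shall compare $V_{\rm eff}$ with the standard one loop expression

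$$V(s)=V_0(s)+W(s^2),\qquad W(t)=\sum_b\int_k\ln\Big(1+\frac{c_bt}{\hat k^2}\Big).\tag{6}$$

Here $\int_k$ is the average over $[-\pi,\pi]^3$ and $\hat k_\alpha=2\sin(k_\alpha/2)$.

We need the shape of $V$ uniformly in $\nu$. Put $w(t)=W(t)/t$ and $I_p(M^2)=\int_k(\hat k^2+M^2)^{-p}$. Then $w(t)=\sum_bc_b\int_0^1I_1(\tau c_bt)\,d\tau$, so that $w(0)$ is finite and

$$-w'=\sum_bc_b^2\int_0^1\tau I_2(\tau c_bt)\,d\tau,\qquad w''=2\sum_bc_b^3\int_0^1\tau^2I_3(\tau c_bt)\,d\tau .\tag{7}$$

Since $\hat k^2\asymp k^2$, we have $-w'\asymp t^{-1/2}$ and $w''\asymp t^{-3/2}$ for bounded $t$. Moreover $-w'$ decreases from infinity to zero. The equations

$$-w'(t_*)=\nu,\qquad\mu_*=-\nu t_*-w(t_*)\tag{8}$$

therefore have a unique solution. It obeys $s_*=\sqrt{t_*}\asymp1/\nu$ and $-w(0)<\mu_*<0$.

The function $D(t)=\nu t+w(t)+\mu_*$ is convex and has its minimum, zero, at $t_*$. For $t\le4t_*$ we have $D''\ge c\nu^3$ and hence $D\ge c\nu^3(t-t_*)^2$. For $t\ge4t_*$ convexity then gives $D\ge c\nu(t-t_*)$. In both cases, with a constant $c_0>0$,

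$$V(s)=s^2\big[\mu-\mu_*+D(s^2)\big],\qquad D(s^2)\ge c_0\nu(s-s_*)^2 .\tag{9}$$

At $\mu=\mu_*$ the minima $0$ and $s_*$ are degenerate, and the barrier between them is at least $c\nu^{-3}$.

For large $\nu$ we use $I_2(M^2)=1/(8\pi M)+O(1)$. This holds because the lattice and continuum integrands differ by at most $C/k^2$ in the Brillouin zone. It gives $-w'=\kappa/(4\pi s)+O(1)$ with $\kappa=[2+(1+z)^{3/2}]/3$, and therefore

$$s_*=\frac{\kappa}{4\pi\nu}\big[1+O(\nu^{-1})\big],\qquad\mu_*+w(0)=\frac{\kappa^2}{16\pi^2\nu}\big[1+O(\nu^{-1})\big].\tag{10}$$

## 4 Nonperturbative bounds on the potential

In this section $|\mu|\le w(0)+1$, so that $\int d^4\psi\,e^{-V_0}\le C$. We divide $\Lambda$ into disjoint cubes of $N^3$ sites. Let $H_\square$ be the sum of those terms of $H$ which lie inside a given cube.

We give the cube coordinates $n\in\{0,\dots,N-1\}^3$ and fix the axial gauge. This sets $U=1$ on a maximal tree, consisting of all links in direction 3, the links in direction 2 with $n_3=0$, and the links in direction 1 with $n_2=n_3=0$. The procedure is exact and has unit Jacobian.

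Let $\psi_o$ be the scalar at the root $n=0$, and write $\psi_i=\psi_o+\chi_i$ and $U_{ij}=e^{A_{ij}}$. The quadratic part of $H_\square$ is

$$H_2=\sum_p|(dA)_p|^2+\sum_{(ij)}|\chi_i-\chi_j-A_{ij}\psi_o|^2,\tag{11}$$

where $d$ is the lattice curl.

Any link can be moved onto the tree, first along direction 3 and then along direction 2, across at most $2N$ plaquettes whose side links are trivial. Each step changes its variable by $|1-U_p|$. Any site is joined to the root by at most $3N$ tree links. The Schwarz inequality thus gives

$$|1-U_{ij}|^2,\ |\chi_i|^2\le CNH_\square,\qquad|A_{ij}|^2,\ |\chi_i|^2\le CNH_2 .\tag{12}$$

These inequalities do not use the W mass. This is why our bounds extend to $s=0$.

**The Gaussian integral.** For $s=|\psi_o|$ consider

$$G(s)=\int dA\,d\chi\;e^{-\beta H_2/2},\qquad f_0=-N^{-3}\ln G(0),\tag{13}$$

with $dA$ normalized to agree with Haar measure at the identity. By (12) the eigenvalues of $H_2$ at $s=0$ lie between $cN^{-4}$ and $C$. Hence $|f_0|\le C\ln\beta$.

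The singular value decomposition of $A\mapsto A\psi_o$ factorizes $G$. The only factors depending on $s$ are those pairing one gauge component of mass $M=\sqrt{c_b}\,s$ with one scalar component. In such a factor $G_M$ we substitute $B_{ij}=A_{ij}-(\chi_i-\chi_j)/M$.

The new variable is unconstrained on all links of the cube. The Jacobian is $M^{N^3-1}$, and the quadratic form becomes $|dB|^2+M^2|B|^2$. The kernel of $d$ consists of the $N^3-1$ gradient modes, whose contribution cancels the Jacobian. Since $G_M$ is continuous at $M=0$ by (12),

$$G_M=G_0\prod_\omega(1+M^2/\omega)^{-1/2},\tag{14}$$

where $\omega$ runs over the nonzero eigenvalues of $d^*d$.

To find these, let $k=\pi\ell/N$ with $\ell\in\{0,\dots,N-1\}^3$. We expand $B$ on the link from $n$ in direction $\alpha$ in the modes

$$\xi_\alpha\sin\big(k_\alpha(n_\alpha+1)\big)\prod_{\alpha'\ne\alpha}\cos\big(k_{\alpha'}(n_{\alpha'}+\tfrac12)\big).$$

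With normalized modes $|dB|^2=\sum_\ell|\hat k\times\xi|^2$, and $\xi_\alpha$ is absent if $\ell_\alpha=0$. If $\ell$ has $p\ge1$ nonzero entries, the eigenvalue $\omega=\hat k^2$ therefore occurs $p-1$ times.

The function $F(k)=\ln(1+M^2/\hat k^2)$ decreases in each $k_\alpha\in[0,\pi]$, so its sums can be compared with integrals. The sum over $p=3$ differs from $N^3\int_kF$ by at most

$$CN^2\int dk_2\,dk_3\,F(0,k_2,k_3)\le CN^2\ln(2+M).$$

The sum over $p=2$ is bounded by the same expression. For $s\le\ln\beta$ we obtain

$$\ln G(s)=-N^3\big[f_0+W(s^2)\big]+O(N^2\ln\beta).\tag{15}$$

**Small fields.** For a constant $K_0$ to be fixed below, put

$$h=K_0N^3\beta^{-1}\ln\beta,\qquad r=C\sqrt{Nh}\asymp\beta^{-3/10}\ln^{1/2}\beta .\tag{16}$$

Suppose that $s\le\ln\beta$ and that $H_\square\le h$ or $H_2\le h$. By (12) all $|A_{ij}|$ and $|\chi_i|$ are then at most $r$. Each of the $O(N^3)$ expressions squared in $H_\square$ differs from its linearization by at most $Cr^2\ln\beta$. The triangle inequality yields

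$$|\sqrt{H_\square}-\sqrt{H_2}|\le CN^{3/2}r^2\ln\beta\le C\sqrt h\,\beta^{-1/10}\ln^{3/2}\beta ,$$

and consequently

$$\beta|H_\square-H_2|\le CN^3\beta^{-1/10}\ln^{5/2}\beta=o(\epsilon N^3).\tag{17}$$

The Haar density is $1+O(r^2)$ per link, and $|V_0(s_i)-V_0(s)|\le C\nu r\ln^3\beta=o(\epsilon)$. For small fields the weight of the cube thus equals $e^{-\beta H_2/2-N^3V_0(s)}$ up to a factor $e^{o(\epsilon N^3)}$. The error in (15) is also $o(\epsilon N^3)$.

**Upper bound.** We drop all terms of $H$ which connect different cubes, since they are nonnegative. The integral $Z(J)$ is then bounded by a product over cubes. Each factor splits into three regions.

1. The region $H_\square>h$ contributes at most $e^{-\beta h/2}C^{N^3}$. We choose $K_0$ so that this is below $e^{-N^3(f_0+\ln\beta)}$.
2. If $H_\square\le h$ and $s>\ln\beta$, all $s_i$ exceed $\frac12\ln\beta$. The quartic potential bounds this contribution by $e^{-cN^3\ln^4\beta}$.
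3. In the remaining region we use (17), extend the integral to all $A$ and $\chi$, and insert (15). The integral over $\psi_o$ has volume at most $C\ln^4\beta$.

Adding the three contributions gives

$$\frac{\ln Z(J)}{|\Lambda|}\le-f_0-\min\Big\{\ln\beta,\ \inf_JV\Big\}+\epsilon .\tag{18}$$

**Lower bound.** Let $0\le s\le2s_*$ and choose $\bar\psi$ with $|\bar\psi|=s$. We fix the axial gauge in every cube and restrict the integration as follows.

- Links between cubes lie within $\beta^{-1/2}$ of unity.
- Every root field lies within $\beta^{-1/2}$ of $\bar\psi$.
- In every cube $H_2\le h$ and $|X|\le\beta^{-1/2}$, where the vector $X$ collects the $O(N^2)$ components of $A$ and $\chi$ on the surface of the cube.

All $s_i$ then belong to $J_s$. A term of $H$ connecting different cubes involves only connecting links and surface variables, so it is at most $C/\beta$. These terms and the first two restrictions together cost at most a factor $e^{-CN^2\ln\beta}$ per cube.

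It remains to estimate the probability of the third restriction in the Gaussian measure (13). By (12) each component of $X$ has variance at most $CN/\beta$. Its covariance matrix $\Gamma$ therefore has norm at most $CN^3/\beta$. Write $X=\Gamma^{1/2}Y$ with independent standard Gaussian components of $Y$. If all of these are at most $N^{-3}$ in modulus, then $|X|\le\beta^{-1/2}$. This has probability at least $e^{-CN^2\ln\beta}$.

On the other hand, the Gaussian mean of $e^{\beta H_2/4}$ is at most $C^{N^3}$. The probability of $H_2>h$ is thus below $e^{-N^3}$, which is negligible in comparison. Using (15), (17) and $0\le W'\le w(0)$, we find

$$\frac{\ln Z}{|\Lambda|}\ge\frac{\ln Z(J_s)}{|\Lambda|}\ge-f_0-V(s)-\epsilon .\tag{19}$$

For $s\le2s_*$ the function $V$ is bounded, and it varies over $J_s$ by at most $C\nu\beta^{-1/4}\le\epsilon$. Combining (18) and (19) gives our first result,

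$$\boxed{\;|V_{\rm eff}(s)-f_0-V(s)|\le2\epsilon\qquad\text{for all }0\le s\le2s_*.\;}\tag{20}$$

The error is at most a fraction $C\epsilon\nu^3$ of the barrier.

## 5 First order transition

An approximate formula cannot by itself distinguish a discontinuity from a rapid crossover. We now exclude the crossover at finite $\beta$. Define

$$\delta=\frac{8\epsilon}{t_*},\qquad\eta^2=\frac{4\delta}{c_0\nu},\qquad\theta=\frac\eta{s_*},\qquad q=e^{-\epsilon N^3}.\tag{21}$$

Then $\delta\asymp\epsilon\nu^2$, $\eta^2\asymp\epsilon\nu$ and $\theta^2\asymp\epsilon\nu^3$ are small, and $q$ vanishes faster than any power of $1/\beta$. We take $|\mu-\mu_*|\le2\delta$.

We cover $\Lambda$ by closed blocks of side $N$, so that neighbouring blocks share a face. A block is *symmetric* if all its sites have $s_i\le2\eta$. It is *broken* if all have $|s_i-s_*|\le2\eta$, and *bad* otherwise. A symmetric and a broken block cannot be neighbours.

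Conditional on the variables in two opposite planes of sites, the two halves of the torus are independent mirror images. The distribution of the $s_i$ is therefore reflection positive, and the chessboard estimate [14] applies. For events $E_1,\dots,E_n$ on distinct blocks, each invariant under the reflections of its block, it states that

$$\mathrm{Prob}(E_1\cap\dots\cap E_n)\le\prod_{j=1}^n\zeta(E_j),\qquad\zeta(E)=\mathrm{Prob}(E\text{ in every block})^{(N/L)^3}.\tag{22}$$

**Bad blocks are rare.** In a bad block at least one of two events occurs. The event $E'$ is that two of its $s_i$ differ by more than $\eta$. The event $E''$ is that all its $s_i$ lie in $J=\{s\ge\eta:|s-s_*|\ge\eta\}$.

Since $|\psi_i-U_{ij}\psi_j|\ge|s_i-s_j|$, the event $E'$ forces a contribution of at least $\eta^2/(3N)$ to $H$ from the links of the block. A link belongs to at most four blocks, and $Z\ge\beta^{-C|\Lambda|}$ by (19). Hence

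$$\zeta(E')\le\exp\Big(-\frac{\beta\eta^2}{24N}+CN^3\ln\beta\Big)\le q .$$

On $J$ we have $s^2(s-s_*)^2\ge\eta^2t_*/4$. Equations (9) and (21) then give

$$V\ge\tfrac12c_0\nu s^2(s-s_*)^2\ge4\epsilon .$$

From (18), and (19) at $s=0$, it follows that $\zeta(E'')\le q$. Summing over the two alternatives in each block, we obtain

$$\mathrm{Prob}(n\text{ given blocks are bad})\le(2q)^n .\tag{23}$$

**The two phases do not mix.** Let the block $Q$ be symmetric and $Q'$ broken. We ignore periodicity and regard the blocks as points of a box in $\mathbb Z^3$. The outer boundary of the connected cluster of symmetric blocks containing $Q$ consists of bad blocks.

For a connected subset of a box, the part of its outer boundary in any component of the complement is connected if diagonal neighbours are admitted [15]. So there is a set of $n\ge1$ bad blocks, connected in this sense, which separates $Q$ from $Q'$.

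This set comes within distance $n$ of $Q$ or $Q'$. For $n\ge L/N$ this is trivial. Otherwise the set lies in a sub-box of side $n$ whose complement is connected, so the sub-box must contain $Q$ or $Q'$. There are at most $(26e)^n$ connected sets of size $n$ through a given block. Uniformly in $Q$, $Q'$ and $L$, we conclude that

$$\mathrm{Prob}(Q\text{ symmetric},\ Q'\text{ broken})\le\sum_{n\ge1}2(2n+1)^3(52eq)^n\le Cq .\tag{24}$$

**The condensate avoids an interval.** Let $\sigma$ be the fraction of broken blocks and $\bar t$ the volume average of $t_i$. By (23) and (24), $\langle\sigma(1-\sigma)\rangle\le Cq$.

Jensen's inequality gives

$$\exp\Big(\frac\nu2|\Lambda|\langle t_i^2\rangle\Big)\le\Big\langle\exp\Big(\frac\nu2\sum_it_i^2\Big)\Big\rangle\le\frac{C^{|\Lambda|}}{Z},$$

so that $\langle t_i^2\rangle\le C\ln\beta$. By the Schwarz inequality, bad blocks contribute at most $C(q\ln\beta)^{1/2}$ to $\langle\bar t\rangle$. On symmetric and broken blocks $t_i$ is within $C\theta t_*$ of $0$ and $t_*$ respectively. Therefore

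$$\langle|\bar t-\sigma t_*|\rangle\le C\theta t_* .\tag{25}$$

Since $\min(\sigma,1-\sigma)\le2\sigma(1-\sigma)$, the mean distance of $\bar t$ from the set $\{0,t_*\}$ is at most $C\theta t_*$.

Suppose now that $f$ is differentiable at $\mu$. Chebyshev's inequality, applied to $\langle e^{\pm\alpha|\Lambda|\bar t}\rangle=Z(\mu\mp\alpha)/Z(\mu)$ with small $\alpha$, shows that $\bar t\to f'(\mu)$ in probability. Thus

$$0\le f'(\mu)\le C\theta t_*\qquad\text{or}\qquad|f'(\mu)-t_*|\le C\theta t_* .\tag{26}$$

**Both alternatives occur.** For $\delta\le\mu-\mu_*\le2\delta$ we have $V\ge\delta t_*/2=4\epsilon$ on $|s-s_*|\le2\eta$. By (18), (19) and (22), a block is broken with probability at most $q$. Equation (25) then selects the first alternative.

For $-2\delta\le\mu-\mu_*\le-\delta$ we have $V(s_*)\le-8\epsilon$, whereas $V\ge-8\delta\eta^2\ge-\epsilon$ for $s\le2\eta$. Using (19) at $s_*$, a block is now symmetric with probability at most $q$. This selects the second alternative.

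The derivative $f'$ is nonincreasing and exists outside a countable set. It can pass from one alternative to the other only by a jump. We have proved the main result of this paper.

*For all couplings in the range (3), the model (1) has a first order phase transition. It occurs at a point $\mu_c$ such that*

$$\boxed{\;|\mu_c-\mu_*|\le C\epsilon\nu^2,\qquad f'(\mu_c-0)-f'(\mu_c+0)=t_*\Big[1+O\big(\sqrt{\epsilon\nu^3}\big)\Big].\;}\tag{27}$$

We used only that the gauge group is a compact Lie group acting transitively on the spheres $|\psi|=s$. The proof therefore also covers the compact abelian Higgs model, with a single $c_b=1$. There it establishes the transition predicted by Halperin, Lubensky and Ma [2].

## 6 Four dimensional theory at nonzero temperature

The result does not depend on dimensional reduction. Consider the action (1) on $L^3\times N_t$ sites, with $N_t$ even and fixed and $T=1/(N_ta)$. The couplings are now $\beta=4/g^2$ and $\nu=4\lambda/g^4$. We show that (20) and (27) hold, with constants depending on $N_t$, if $W$ is replaced by

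$$W_T(t)=\frac3{2N_t}\sum_{k_0}\sum_b\int_k\ln\Big(1+\frac{c_bt}{\hat k_0^2+\hat k^2}\Big).\tag{28}$$

Here $k_0$ runs over the $N_t$ Matsubara frequencies. The modes $k_0\ne0$ add bounded positive terms to (7), so (8) and (9) are unaffected. Cubes and blocks become columns winding around the time direction. Section 5 uses only spatial reflections and goes through with changed constants. In section 4 the one new variable is the Polyakov loop $P$ through the root.

For the upper bound, let $Z_P$ be the integral over one column with this loop fixed and all $s_i\in J$. Cut the column at times $0$ and $N_t/2$. Let $\mathcal F_P$ be the integral over the interior of one half, times the square root of the weight of the two slices. In it the first temporal link above the root is set to $P$ and the others above the root to $1$. Integrating over the two slices gives

$$Z_P=\int\mathcal F_P\mathcal F_1\le\Big(\int\mathcal F_P^2\Big)^{1/2}\Big(\int\mathcal F_1^2\Big)^{1/2}=Z_1 .\tag{29}$$

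The last step holds because $\int\mathcal F_P^2$ describes a column with loop $PP^{-1}=1$.

We may therefore set all temporal links above the root to unity and fix the axial gauge in each time slice. Every other temporal link is joined to the root line by a ladder of at most $3N$ plaquettes with trivial spatial links. So (12) and (17) remain valid.

For the lower bound we put $P$ on a single link and restrict it to $|1-P|\le\beta^{-1/2}$. This costs one power of $\beta^{-C}$ per column. Replacing $P$ by unity changes $\beta H_\square$ by at most $C\sqrt{\beta h}=o(\epsilon N^3)$.

In the Gaussian integral $B$ now obeys one linear constraint: its sum along the root line vanishes. The kernel of $d$ on this hyperplane again consists of the gradients. Equation (14) thus holds with the nonzero eigenvalues $\omega'_1\le\omega'_2\le\dots$ of the restricted form.

These interlace with the unrestricted nonzero eigenvalues, $\omega_{j-1}\le\omega_j'\le\omega_j$, where $\omega_0=0$ belongs to the constant temporal field. A field orthogonal to the gradients has norm at most that of its axial gauge representative, so (12) gives $\omega'_1\ge cN^{-4}$. Replacing $\omega'_j$ by $\omega_j$ therefore changes $\ln G$ by $O(\ln\beta)$.

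The unrestricted eigenvalues are $\hat k_0^2+\hat k^2$, with multiplicity $p$ instead of $p-1$. This yields (15) with $W_T$ and with volume $N_tN^3$, and completes the proof.

Performing the Matsubara sum gives

$$W_T(t)=\frac32\sum_b\int_k\int_{E(0)}^{E(c_bt)}dE\,\coth\frac{N_tE}2,\qquad4\sinh^2\frac{E(M^2)}2=\hat k^2+M^2 .\tag{30}$$

This decreases strictly with $N_t$, so $\mu_*=-\min_t(\nu t+W_T/t)$ increases strictly. Take $N_t<N_t'$, fix $\nu$, and choose $\mu$ between the two values of $\mu_*$. For large $\beta$ the same bare theory is then in the Higgs phase at the lower temperature and in the symmetric phase at the higher one.

## 7 Critical temperature and W-boson condensation

We return to three dimensions and to physical units. For sufficiently small $x$ the range (3) reads

$$\nu_0\,x^{-1}\le\frac4{g_3^2a}\le x^{-31/30}.\tag{31}$$

It extends from $am_W$ of order one down to $am_W\asymp x^{1/30}$.

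We subtract the linear divergence due to the gauge bosons by defining $y=\frac\beta8[\mu+w(0)]$. According to the lattice-continuum relations [16], this differs from the $\overline{\rm MS}$ parameter $m_3^2/g_3^4$ at scale $g_3^2$ by $O(\nu+\ln\beta)$. That difference lies within the error below. Equations (2), (10) and (27) give

$$y_c=\frac{\kappa^2}{128\pi^2x}\big[1+O(\nu^{-1}+\theta^2)\big],\qquad\frac{\Delta\langle\varphi^\dagger\varphi\rangle}{g_3^2}=\frac{\kappa^2}{128\pi^2x^2}\big[1+O(\nu^{-1}+\theta)\big].\tag{32}$$

For $\kappa=1$ the coefficients agree with the leading terms of [6]. Both errors vanish whenever $x\to0$ and $am_W\to0$ within (31).

The critical temperature follows from $y(T_c)=y_c$ once the matching to four dimensions is specified. For a matching of the form $m_3^2=\gamma T^2-M_h^2/2$ and $g_3^2=g^2T$, as in [1], one has $M_h^2/(2T_c^2)=\gamma-g^4y_c$. Equation (32) then bounds $T_c$ from both sides. The matching itself is an input and is not part of the proof.

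W-boson condensation lowers the potential near the origin, and its size was the main uncertainty in [1]. By (20), condensation, the running of the gauge coupling and all other corrections together change $V_{\rm eff}(s)-V_{\rm eff}(0)$ by at most $4\epsilon$ for $s\le2s_*$. In the range (31) this is a vanishing fraction of the barrier as $x\to0$, whatever the infrared dynamics of the symmetric phase may be. The bound is much larger than the expected condensate, which is of order $\beta^{-3}$ per site, so it does not determine $K$.

## 8 Conclusions

We have proved that gauge boson fluctuations produce a first order transition in the bosonic electroweak theory on the lattice, both in three dimensions and in four dimensions at nonzero temperature. The effective potential is controlled across the whole barrier and at both minima. The transition point and the jump of the condensate follow with asymptotically vanishing relative error.

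The result has clear limits. We have not evaluated $\beta_0$, and our exponents make it very large. At the couplings used in simulations, the numerical determinations of [5,6] remain the best available. The lattice spacing tends to zero only together with $x$, and the limit $a\to0$ at fixed $x$ is not established. Nor do we treat the endpoint of the first order line or the nucleation rate.

Section 5 needs only reflection positivity and bounds on constrained free energies. A multiscale version of (18) and (19), with an error small compared to the barrier uniformly in $a$, is therefore the natural next step towards the continuum theory.

## References

[1] B. Bergerhoff and C. Wetterich, *The strongly interacting electroweak phase transition*, HD-THEP-94-31, Nucl. Phys. B440 (1995) 171.

[2] S. Coleman and E. Weinberg, Phys. Rev. D7 (1973) 1888; B. I. Halperin, T. C. Lubensky and S.-K. Ma, Phys. Rev. Lett. 32 (1974) 292; D. A. Kirzhnits and A. D. Linde, Ann. Phys. 101 (1976) 195.

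[3] A. D. Linde, Phys. Lett. B96 (1980) 289.

[4] K. Kajantie, M. Laine, K. Rummukainen and M. Shaposhnikov, Phys. Rev. Lett. 77 (1996) 2887.

[5] O. Gould, S. Güyer and K. Rummukainen, arXiv:2205.07238.

[6] A. Ekstedt, O. Gould and J. Löfgren, arXiv:2205.07241; A. Ekstedt, P. Schicho and T. V. I. Tenkanen, arXiv:2405.18349.

[7] K. Osterwalder and E. Seiler, Ann. Phys. 110 (1978) 440; E. Fradkin and S. Shenker, Phys. Rev. D19 (1979) 3682.

[8] S. Chatterjee, arXiv:2401.10507; S. Chatterjee and O. Yakir, arXiv:2509.19176; F. Rajasekaran, O. Yakir and Y. Zhou, arXiv:2603.24555.

[9] R. Kotecký and S. B. Shlosman, Commun. Math. Phys. 83 (1982) 493.

[10] A. C. D. van Enter and S. B. Shlosman, cond-mat/0306362.

[11] S. Chatterjee, J. Funct. Anal. 271 (2016) 2944; see also C. Brennecke, arXiv:2511.07297.

[12] M. Biskup, L. Chayes and S. A. Kivelson, Ann. Henri Poincaré 5 (2004) 1181.

[13] M. Biskup and R. Kotecký, Commun. Math. Phys. 264 (2006) 631.

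[14] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. 62 (1978) 1; M. Biskup, math-ph/0610025.

[15] J.-D. Deuschel and Á. Pisztora, Probab. Theory Relat. Fields 104 (1996) 467; Á. Timár, arXiv:0711.1713.

[16] M. Laine, Nucl. Phys. B451 (1995) 484; M. Laine and A. Rajantie, Nucl. Phys. B513 (1998) 471.
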